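# Local regularization of sparse random matrices and the semidefinite threshold for community detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a symmetric $n\times n$ random matrix with i.i.d. entries above the diagonal and an average of $d$ non-zero entries per row. The cheapest diagonal matrix dominating $A$, or its centering, is given by a semidefinite program. The standard relaxations of maximum cut and minimum bisection are special cases. We prove that this program and its dual are both solved, up to an error $\epsilon n$, by rules which inspect only neighborhoods of bounded radius. This answers a question of Fan and Montanari. We then show that the value of the program detects a planted bisection exactly above a sharp threshold $\lambda_{\rm SDP}(d)$, and that
$$\lambda_{\rm SDP}(d)=1+\frac{1+o(1)}{8d}\qquad(d\to\infty),$$
in agreement with a prediction of Javanmard, Montanari, and Ricci-Tersenghi. In particular, the relaxation misses the Kesten–Stigum threshold for every large $d$.

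## 1. Introduction

The basic semidefinite program of a real symmetric $n\times n$ matrix $Y$ is
$$\operatorname{SDP}(Y):=\max_{\|\sigma_u\|=1}\sum_{u,v}Y_{uv}\langle\sigma_u,\sigma_v\rangle=\min\{\operatorname{Tr}\Lambda:\ \Lambda\text{ diagonal},\ Y\preceq\Lambda\}.$$
The weights $\Lambda$ regularize $Y$. If they are non-negative with average $s$, then deleting the $\epsilon n$ rows and columns of largest weight leaves no eigenvalue above $s/\epsilon$. Weights of this kind, supplied by Grothendieck–Pietsch factorization, drive the regularization theorems of Le, Levina, and Vershynin [LLV], Rebrova and Vershynin [RV], and Jain, Sah, and Sawhney [JSS]. The bound of [JSS] is optimal up to a constant. Its extremal examples are sparse, and the factorization is the one expensive step of its algorithm.

On sparse matrices, the exact optimum matters as well. Let $J=\mathbf 1\mathbf 1^T/n$, and let $A$ be the adjacency matrix of a graph of average degree $d$. Then $\operatorname{SDP}(-A)$ is the Goemans–Williamson relaxation of maximum cut, while $\operatorname{SDP}(A-dJ)$ relaxes minimum bisection. After work of Guédon and Vershynin [GV] and of Montanari and Sen [MS], Fan and Montanari proved the following.

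**Theorem 1.1** ([FM])**.** *Let $A$ be the adjacency matrix of $G(n,d/n)$, with $d>1$ fixed. With high probability,*
$$2\sqrt d\Big(1-\frac{5+o_d(1)}{8d}\Big)-o(1)\le\frac1n\operatorname{SDP}(A-dJ)\le2\sqrt d\Big(1-\frac1{2d}\Big)+o(1),$$
*and the lower bound is achieved by local algorithms.*

We address three problems raised by this result.

### 1.1. Local solutions and local weights

Fan and Montanari [FM, Section 1] asked whether local algorithms can solve semidefinite programs on a large class of random graphs. The value is known for random regular graphs [MS] and for random lifts [MOSW], where the local geometry is deterministic. In $G(n,d/n)$, by contrast, the optimal weight of a vertex may depend on arbitrarily large neighborhoods.

View $A$ as a weighted graph, and let $B_r(u)$ be the weighted ball of radius $r$ rooted at $u$. *Local weights* are numbers $\Lambda_u$ given by a fixed function of $B_r(u)$. A *local solution* assigns to each $u$ a unit vector $\sigma_u=(\sigma_u(y))_{y\in\{0\}\cup[n]}$ with blocks $\sigma_u(y)\in\mathbb R^q$. This vector is supported on $\{0\}\cup B_r(u)$ and is computed from $B_r(u)$ by a fixed isomorphism-equivariant rule. Neither $r$ nor $q$ depends on $n$.

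**Theorem 1.2.** *Fix $d>0$, $\theta\in\mathbb R$, and a probability measure $\mu$ on $\mathbb R\setminus\{0\}$ with finite mean. Let $A$ be symmetric with zero diagonal, with i.i.d. entries of law $(1-d/n)\delta_0+(d/n)\mu$ above the diagonal. Then $\operatorname{SDP}(A-\theta J)/n$ converges in probability to a constant $s$. For every $\epsilon>0$, there are a local solution $\sigma$ and local weights $\Lambda$ such that, with high probability,*
$$\sum_{u,v}(A-\theta J)_{uv}\langle\sigma_u,\sigma_v\rangle\ge(s-\epsilon)n,\qquad A-\theta J\preceq\Lambda,\qquad\operatorname{Tr}\Lambda\le(s+\epsilon)n.$$

*Remark.* The algorithms in [FM] output random scalars whose covariance is the solution. Pairing $\sigma_u$ with a standard Gaussian vector puts ours in that form, except that the block $0$ uses $q$ Gaussians shared by all vertices. Our proof gives no bound on $r$ in terms of $\epsilon$.

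### 1.2. A sharp threshold for detection

In the stochastic block model, the vertices receive independent uniform labels $x_u\in\{\pm1\}$. Each pair $uv$ is then joined independently with probability $(1+\beta x_ux_v)d/n$, where $\beta\in[0,1]$. Put $\lambda=\beta\sqrt d$. The model can be distinguished from $G(n,d/n)$ with vanishing error if $\lambda>1$, and cannot if $\lambda<1$ [MNS]. This is the Kesten–Stigum threshold.

The test based on $\operatorname{SDP}(A-dJ)$ succeeds for $\lambda>1+o_d(1)$ [MS], and indeed for $\lambda>1+Cd^{-1/4}$ [FM]. We show that it has a sharp threshold of its own. Write $s(d)$ for the limit in Theorem 1.2 when $\mu=\delta_1$ and $\theta=d$.

**Theorem 1.3.** *For each $d>1$, there is $\lambda_{\rm SDP}(d)\in[1,\sqrt d]$ such that the following holds in the stochastic block model.*

1. *If $\lambda\le\lambda_{\rm SDP}(d)$, then $\operatorname{SDP}(A-dJ)/n\to s(d)$ in probability.*
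2. *If $\lambda>\lambda_{\rm SDP}(d)$, then there is $\delta>0$ such that $\operatorname{SDP}(A-dJ)/n\ge s(d)+\delta$ with high probability.*

### 1.3. Location of the threshold

Using simulations and an approximate cavity computation, Javanmard, Montanari, and Ricci-Tersenghi [JMR] predicted that the transition of the relaxation lies strictly above $1$, at about $1+1/(8d)$ for large $d$. The semirandom lower bounds of Moitra, Perry, and Wein [MPW] also suggest a gap. Our last result confirms the prediction for detection, and settles the second-order term in Theorem 1.1.

**Theorem 1.4.** *As $d\to\infty$,*
$$s(d)=2\sqrt d\Big(1-\frac5{8d}+O(d^{-2})\Big)\qquad\text{and}\qquad\lambda_{\rm SDP}(d)=1+\frac{1+o(1)}{8d}.$$

*Remark.* We obtain $\lambda_{\rm SDP}(d)>1$ only for large $d$. We do not treat estimation of the labels from the optimizer, which is also studied in [JMR].

### 1.4. Organization

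In Section 2, we solve the dual program on the Galton–Watson tree. The resulting weights are only measurable. Section 3 proves a non-backtracking estimate by the trace method of Bordenave [Bo]. Section 4 uses it to turn the weights on the tree into local weights on the finite graph. Section 5 analyzes the optimal weights for large $d$, and Section 6 assembles the theorems.

### 1.5. Notation

Until Section 6, $\mu$ has finite support. The model of Theorem 1.2 is referred to as the case $\beta=0$. Whenever labels are used, $\mu=\delta_1$ and $\theta=d$. We write $D_u$ for the degree of $u$ and put $K_u=|\theta|+\sum_v|A_{uv}|$, so that $A-\theta J\preceq K$. Functions are identified with diagonal operators.

Let $(T,o)$ be the Galton–Watson tree with Poisson$(d)$ offspring and i.i.d. edge weights $A_{uv}\sim\mu$. Its labelled version has $x_o$ uniform, and the products $x_ux_v$ along edges are independent with mean $\beta$. These trees are the local limits of our models: vertex averages of bounded local functions converge in probability to their expectations.

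For a function $f$ of rooted trees, write $f_v=f(T,v)$. We freely use the mass transport principle $\mathbb E\sum_vF(o,v)=\mathbb E\sum_vF(v,o)$. Under $\mathbb E_{\rm e}:=d^{-1}\mathbb E\sum_{v\sim o}$, the tree consists of two independent copies of $T$ joined by an edge. On the space $L^2$ of functions of $(T,o)$, set $Af=\sum_vA_{ov}f_v$ and $Jf=\mathbb Ef$. Finally, $|y|$ is the distance from $o$ to $y$, and $w(u,y)$ is the product of edge weights $w$ along the path from $u$ to $y$.

## 2. The optimal weights on the tree

A *field* is defined like a local solution, except that $\|\sigma_u\|$ need only be bounded. Put
$$p(\sigma)=\|\sigma_o\|^2,\qquad e(\sigma)=\mathbb E\sum_{v\sim o}A_{ov}\langle\sigma_o,\sigma_v\rangle-\theta\|\mathbb E\sigma_o(0)\|^2 .$$
Let $s$ be the supremum of $e(\sigma)$ over fields with $p\equiv1$. Let $s_\beta\ge s$ be the same supremum over fields which may also read the labels. By local convergence, with high probability
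$$\operatorname{SDP}(A-\theta J)\ge(s-o(1))n,\tag{2.1}$$
and in the block model the same holds with $s_\beta$ in place of $s$.

**Proposition 2.1.** *There is a measurable function $\Lambda^*$ of $(T,o)$, with $0\le\Lambda^*\le2K$ and $\mathbb E\Lambda^*=s$, such that:*

*(i) almost surely, $\Lambda^*-A\succeq0$ on finitely supported vectors on $T$;*

*(ii) $\langle f,(\Lambda^*-A+\theta J)f\rangle_{L^2}\ge0$ for every bounded $f$.*

*If $s_\beta=s$, then (ii) also holds for functions of the labelled tree.*

The two conditions parallel the random and structured spectra studied in [JT].

*Proof.* Direct sums show that the pairs $(p(\sigma),e(\sigma))$ form a convex cone. Normalize a field, using a fixed unit vector wherever it vanishes. This changes each of $\langle\sigma_u,\sigma_v\rangle$ and $\langle\sigma_u(0),\sigma_v(0)\rangle$ by at most $|\sqrt{p_up_v}-1|\le|p_u-1|+|p_v-1|$. Hence
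$$\min_{|\Lambda|\le2K}\big(e-\mathbb E[\Lambda(p-1)]\big)=e-2\mathbb E[K|p-1|]\le s.$$
The set $\{|\Lambda|\le2K\}$ is convex and weakly compact in $L^2$. By the minimax theorem, it contains $\Lambda^*$ such that $e-\mathbb E[\Lambda^*p]+\mathbb E\Lambda^*\le s$ for all fields. The zero field gives $\mathbb E\Lambda^*\le s$, and scaling gives
$$Q(\sigma):=\mathbb E[\Lambda^*p(\sigma)]-e(\sigma)\ge0.$$
Taking $p\equiv1$ shows that $\mathbb E\Lambda^*=s$. Fields supported on the block $0$ give (ii) for local $f$, and the general case follows by dominated convergence.

Suppose that, with positive probability, the restriction of $\Lambda^*-A$ to $B_r(o)$ has a negative eigenvalue. On a tree, the signs of $A$ can be conjugated away. Thus, by Perron–Frobenius, there is a unique unit bottom eigenvector $k_o$ with $k_o(o)>0$. Replace it by $0$ if its eigenvalue is non-negative, or if $|B_{2r}(o)|$ exceeds a large constant. Then $\sigma_u(y)=k_y(u)$, with $\sigma_u(0)=0$, is a bounded almost sure limit of fields. By mass transport, $Q(\sigma)=\mathbb E\langle k_o,(\Lambda^*-A)k_o\rangle<0$, a contradiction. This proves (i), and hence $\Lambda^*\ge0$.

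Finally, take unlabelled local solutions $\sigma^j$ with $e(\sigma^j)\to s$, so that $Q(\sigma^j)\to0$. Put
$$\Lambda^j=\sum_{v}A_{ov}\langle\sigma^j_o,\sigma^j_v\rangle-\theta\langle\sigma^j_o(0),\mathbb E\sigma^j_o(0)\rangle .$$
For bounded local $f$, the bilinear form of $Q$ satisfies $Q(\sigma^j,f\sigma^j)=\mathbb E[f(\Lambda^*-\Lambda^j)]$. This tends to $0$ by Cauchy–Schwarz, so $\Lambda^j\to\Lambda^*$ weakly. If $s_\beta=s$, the same sequence converges weakly to the optimal weights of the labelled problem, by the same argument. These weights therefore equal $\Lambda^*$. ∎

### 2.1. Parametrizing the weights

For symmetric edge weights $w_{uv}\in(-1,1)$ on a locally finite graph, the weighted Bethe Hessian (see [WF]) is
$$(H(w)f)_u=f_u+\sum_{v\sim u}\frac{w_{uv}^2f_u-w_{uv}f_v}{1-w_{uv}^2}.$$
We have $H(w)f=\xi$ if and only if there is a function $\varphi$ on directed edges with
$$\varphi_{uv}=w_{uv}\Big(\xi_v+\sum_{y\sim v,\ y\ne u}\varphi_{vy}\Big),\qquad f_u=\xi_u+\sum_{v\sim u}\varphi_{uv}.\tag{2.2}$$
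Indeed, given the second equation, the first is equivalent to $\varphi_{uv}=w_{uv}(f_v-w_{uv}f_u)/(1-w_{uv}^2)$. On a tree, direct substitution gives
$$H(w)\,w(\cdot,y)=\delta_y.\tag{2.3}$$

Given a function $g\ge0$ on vertices, define $w=w(g)$, $\Lambda(g)$, and $\mathcal H(g)$ by
$$\frac{w_{uv}}{1-w_{uv}^2}=A_{uv}\sqrt{g_ug_v},\qquad\Lambda(g)_u=\frac{H(w)_{uu}}{g_u}\quad(g_u>0),\qquad\mathcal H(g)=H(w)+\theta\sqrt gJ\sqrt g.$$
Then $\mathcal H(g)$ is the identity on $\{g=0\}$, and equals $\sqrt g(\Lambda(g)-A+\theta J)\sqrt g$ on $\{g>0\}$.

For $z>0$ and $\Delta\in\mathbb N$, restrict $\Lambda^*+z-A$ to the vertices of $T$ of degree at most $\Delta$. Let $G_z$ be the inverse of this restriction on $\ell^2$, extended by zero. Put $g_z(u)=G_z(u,u)$ and $w_z=w(g_z)$. The next lemma is a form of Aomoto's equations [Ao].

**Lemma 2.2.** *On vertices of degree at most $\Delta$,*
$$(\Lambda^*+z)^{-1}\le g_z\le z^{-1},\qquad\Lambda(g_z)=\Lambda^*+z,\qquad G_z(u,y)=\sqrt{g_z(u)g_z(y)}\,w_z(u,y).$$
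*For $z$ in a compact subset of $(0,\infty)$, there are deterministic $C$ and $\rho<1$ with $\sum_{|y|=k}w_z(o,y)^2\le C\rho^k$ for all $k$.*

*Proof.* The restricted operator has spectrum in $[z,L]$ for a deterministic $L$. This and Jensen's inequality give the bounds on $g_z$. If $v$ separates $u$ from $y$, the Schur complement formula gives $G_z(u,y)G_z(v,v)=G_z(u,v)G_z(v,y)$. Hence $g_z^{-1/2}G_zg_z^{-1/2}$ has entries $w(u,y)$ for some edge weights $w\in(-1,1)$. By (2.3), its inverse is $H(w)$. Comparing entries gives $w=w_z$ and $\Lambda(g_z)=\Lambda^*+z$.

In the series $G_z=L^{-1}\sum_j(I-(\Lambda^*+z-A)/L)^j$, only the terms with $j\ge k$ reach distance $k$. This proves the last assertion. ∎

When $\mu=\delta_1$, the same series shows that the entries of $G_z$ are non-negative and decreasing in $z$. The threshold will be determined by
$$\chi_{z,\Delta}(\beta)=\mathbb E\sum_y\beta^{|y|}G_z(o,y).$$

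**Lemma 2.3.** *If $s_\beta=s$, then $\chi_{z,\Delta}(\beta)\le1/z$ for all $z$ and $\Delta$.*

*Proof.* Consider functions of the labelled tree which are supported on $\{D_o\le\Delta\}$ and are odd under $x\mapsto-x$. They have mean zero. By Proposition 2.1, the compression $Y$ of $L-\Lambda^*+A$ to this space satisfies $0\preceq Y\preceq L$ for large $L$. For $f=x_o\mathbb 1_{D_o\le\Delta}$, we get
$$\mathbb E\sum_y\beta^{|y|}Y^j(o,y)=\langle f,Y^jf\rangle\le L^j.$$
The entries of $Y$ are non-negative. Multiply by $(L+z)^{-j-1}$ and sum over $j$. ∎

## 3. Controlling the non-backtracking operator

Fix constants $R\ge2$, $k$, $c_0>0$, and a finite set of colors with a fixed-point-free involution $c\mapsto\bar c$. Consider at most $n$ vertices, each with at most $R$ colored half-edges. Assume that each color $c$ appears $N_c=N_{\bar c}\ge c_0n$ times. For each pair $\{c,\bar c\}$, match the half-edges of these two colors by an independent uniform bijection.

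We use the following matrices indexed by half-edges.

- $M$ is the permutation matrix of the matching.
- $W_{hh'}$ is $1$ if $h\ne h'$ lie at the same vertex, and $0$ otherwise.
- $\Pi$ is the orthogonal projection onto functions of the color.
- $P=\mathbb EM=M\Pi=\Pi M$.

An *edge* is any pair $e=\{h,h'\}$ with conjugate colors, matched or not, and $p_e=P_{hh'}$. A *path* of length $j$ is a sequence $\gamma=(h_1,h_1',\dots,h_j,h_j')$ in which each $\{h_i,h_i'\}$ is an edge and $W_{h_i'h_{i+1}}=1$.

Let $w$ map colors to $[-1,1]$, with $w(c)=w(\bar c)$, and put $w(\gamma)=\prod_iw(h_i)$. Call $w$ *contracting* if $w(\gamma)^2\le2/3$ for all paths of length $k$, and $(w^2PW)^k$ has row sums at most $2/3$. Let $B_w=w(M-P)W$.

**Proposition 3.1.** *With high probability, simultaneously for all contracting $w$, the matrix $I-B_w$ is invertible and*
$$\|\Pi W((I-B_w)^{-1}-I)\Pi\|=o(1).$$

We start with a moment bound of the type used in [Bo].

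**Lemma 3.2.** *Consider distinct edges $e$ with multiplicities $m_e\ge1$ summing to at most $\log^2n$. Among the edges of multiplicity one, suppose that $a$ share no half-edge with another edge, and $b$ do. Then, for large $n$,*
$$\Big|\mathbb E\prod_e(M_e-p_e)^{m_e}\Big|\le4\cdot2^bn^{-a/3}\prod_ep_e.$$

*Proof.* Call those $a$ edges isolated. For every other edge, write $(M_e-p_e)^{m_e}=\alpha_eM_e+(-p_e)^{m_e}$ with $|\alpha_e|\le1$, and expand the product. A given set $S$ of these edges is matched with probability at most $2\prod_{e\in S}p_e$.

Condition on this event. For each color pair, what remains is a uniform bijection on $N'\ge N_c-\log^2n$ points. Any $i$ isolated edges of this pair are all matched with probability
$$\frac1{N'(N'-1)\cdots(N'-i+1)}=\mathbb E\Gamma^{-i},\qquad\Gamma\sim\mathrm{Gamma}(N'+1).$$
Suppose that the pair has $j$ isolated edges, and put $p=1/N_c$. Their contribution has absolute value
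$$|\mathbb E(\Gamma^{-1}-p)^j|\le\|\Gamma^{-1}\|_{2j}^j\,\|1-p\Gamma\|_{2j}^j\le(Cp\log^2n/\sqrt n)^j\le(pn^{-1/3})^j.$$
Summing over $S$ leaves the product of $p_e+p_e^{m_e}$ over the non-isolated edges. This is at most $2^{b+1}$ times the product of their $p_e$. ∎

Put $\ell=\lceil\log^{2/3}n\rceil$.

**Lemma 3.3.** *There is $\rho_1<1$ such that, with high probability, $\|B_w^\ell\|\le\rho_1^\ell$ for all contracting $w$.*

*Proof.* There are $C$ and $\rho<1$ such that, for contracting $w$ and paths $\gamma$ of any length $j$,
$$|w(\gamma)|\le C\rho^j,\qquad\|(w^2PW)^j\|_{\infty\to\infty}\le C\rho^{2j}.\tag{3.1}$$
Call a path *tangled* if it uses more distinct edges than vertices. Expanding the matrix product as a sum over paths gives $B_w^\ell=(U+U')W$. Here $U$ collects the untangled paths of length $\ell$, and $U'$ the tangled ones.

*Tangled paths.* First moment bounds show that, with high probability, the matched graph has no tangled path of length at most $\ell$, and at most $n^{1/4}$ of its balls of radius $\ell$ contain a cycle. Assume this.

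Bound $|M-P|$ entrywise by $M+P$. Each step then either follows the matching or jumps to a uniform half-edge of the conjugate color. Suppose that every jump lands at a vertex whose $\ell$-ball is a tree containing no previously visited vertex. Then the path is untangled. Each jump fails this condition with probability $O(n^{-3/4})$.

Hence the absolute row sums of $U'$ are $O(\ell(2R)^\ell n^{-3/4})$. By reversal, so are its absolute column sums. Schur's test gives $\|U'\|\le n^{-1/2}$ for all $w$.

*Untangled paths.* Fix $w$ and expand $\mathbb E\operatorname{Tr}(UU^T)^\ell$ over $2\ell$-tuples of untangled paths. Their union is a connected multigraph $\mathcal G$, with $\kappa=|E|-|V|+1\ge0$. Mark the endpoints of the paths and the vertices of degree at least three.

All leaves are endpoints, so there are at most $2\kappa+4\ell$ marked vertices. They split $\mathcal G$ into $q\le3\kappa+4\ell$ chains with unmarked interiors. The number of marked vertices is $q+1-\kappa$, and each path is a concatenation of whole chains.

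The *shape* of a tuple is the isomorphism class of $\mathcal G$ together with its $2\ell$ walks. Given $\kappa$, there are $\ell^{O(\kappa+\ell)}$ choices for $\mathcal G$. An untangled path consists of a simple path, a stretch winding around one cycle, and another simple path. The graph $\mathcal G$ has at most $2^\kappa$ cycles, and at most $2^\kappa$ simple paths with given ends. Thus the number of shapes is at most
$$\ell^{O(\kappa+\ell)}\big(\ell^{O(1)}8^\kappa\big)^{2\ell}=n^{o(1)(\kappa+1)}.$$

Fix a shape. For each chain traversed at least twice, cut two traversals out of the walks. At most $2q+2\ell$ pieces remain, and we bound their weights by the first part of (3.1). Next, apply Lemma 3.2, choose the images of the marked vertices, and sum over the realizations of each chain.

A chain of length $j$ traversed at least twice contributes $\sum\prod p_ew_e^2\le Cn^{-1}\rho^{2j}$, by (3.1). A chain traversed once contributes $\sum\prod p_e\le Cn^{-1}R^j$. The chains of the second kind have total length $a+b$. Two edges can share a half-edge only at a marked vertex, so $b\le2q$. Therefore $R^{a+b}2^bn^{-a/3}\le C^q$.

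The shape thus contributes at most $C^{\kappa+\ell}n^{1-\kappa}\rho^{2\ell^2}$. Summing over shapes gives
$$\mathbb E\|U\|^{2\ell}\le n^{1+o(1)}\rho^{2\ell^2}.$$
With probability at least $1-1/n$, we obtain $\|U\|\le n^{3/(2\ell)}\rho^\ell=(\rho+o(1))^\ell$.

Finally, $w\mapsto B_w^\ell$ is $\ell R^\ell$-Lipschitz. The contracting functions have a net of mesh $(\rho/R)^\ell$ and size $n^{o(1)}$. A union bound over this net completes the proof. ∎

*Proof of Proposition 3.1.* Since $\|B_w\|\le R$, Lemma 3.3 gives $\sum_{j>L\ell}\|B_w^j\|=o(1)$ for a large constant $L$. It remains to treat $\Pi WB_w^j\Pi$ for $1\le j\le L\ell$.

Work in the orthonormal basis of color indicators, and split each entry according to the colors of $h_1,\dots,h_j$. This produces $n^{o(1)}$ terms. Each is a product of weights times a variable
$$Y=\frac1n\sum_\gamma\alpha(\gamma)\prod_{i\le j}(M-P)_{h_ih_i'},$$
where $\alpha$ is bounded, deterministic, and independent of $w$.

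By Lemma 3.2, paths with distinct vertices contribute at most $C^jn^{-1/3}$ to $|\mathbb EY|$. Every other path has at least as many edges as vertices. Classify these paths by their pattern of coinciding vertices and by the half-edges used at each vertex. This shows that they contribute at most $(Cj)^{Cj}/n=n^{-1+o(1)}$.

Exchanging two partners in the matching changes $Y$ by at most $C^j/n$, because $M+P$ and $W$ have bounded row and column sums. By Azuma's inequality, with high probability all these variables satisfy $|Y|\le n^{-1/4}$. ∎

## 4. Controlling the smallest eigenvalue

The aim of this section is to transfer $\Lambda^*$ to the finite graph.

**Proposition 4.1.** *Let $\epsilon>0$ and $\Delta\in\mathbb N$. Suppose that $\beta=0$ or $\chi_{\epsilon,\Delta}(\beta)<\infty$. Then there are local weights $\Lambda$, not using the labels, such that with high probability*
$$A-\theta J\preceq\Lambda\qquad\text{and}\qquad\operatorname{Tr}\Lambda\le\big(s+2\epsilon+2\mathbb E[K\mathbb 1_{D_o>\Delta}]\big)n.$$

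### 4.1. A finite-dimensional criterion

Fix $r\ge1$ and $R\ge2$, and call a vertex *hidden* if its degree exceeds $R$. For a directed edge $uv$, set $\tau_j(uv)=\dagger$ for all $j$ if $v$ is hidden. Otherwise, let $\tau_0(uv)=\emptyset$, and let $\tau_{j+1}(uv)$ be the multiset of pairs $(A_{vy},\tau_j(vy))$ over $y\sim v$, $y\ne u$.

Let $\tau(u)$ be $\dagger$ if $u$ is hidden, and otherwise the multiset of pairs $(A_{uv},\tau_{r-1}(uv))$ over $v\sim u$. A function is *simple* if, for some $r$ and $R$, it depends only on $\tau(u)$ and vanishes at hidden vertices.

An edge between non-hidden vertices has the color
$$c(uv)=(A_{uv},\tau_r(vu),\tau_r(uv)),$$
which determines $\tau(u)$ and $\tau(v)$. In $T$, the colors of the edges pointing away from the root form a multi-type branching process. Indeed, given their values of $\tau_r$, disjoint branches are independent copies of $T$ conditioned on those values.

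For a simple $g\ge0$ with $w=w(g)$, the *mean equations* are
$$\varphi_{uv}=w_{uv}\,\mathbb E_{\rm e}\Big[\xi_v+\sum_{y\ne u}\varphi_{vy}\,\Big|\,c(uv)\Big],\qquad m=\mathbb E\Big[\sqrt{g_o}\Big(\xi_o+\sum_v\varphi_{ov}\Big)\Big],\qquad\xi=-\theta m\sqrt g.\tag{4.1}$$
The unknowns are $m\in\mathbb R$ and a function $\varphi$ of the color, extended by zero to uncolored edges. Define
$$\operatorname{cost}(g)=\mathbb E[\Lambda(g)\mathbb 1_{g>0}]+2\mathbb E[K\mathbb 1_{g=0}].$$

**Lemma 4.2.** *Consider a family of simple functions $g\ge0$ with common $r,R$, depending continuously on a parameter in a compact interval. Suppose that:*

*(a) for some $k,k'\ge1$, every member almost surely satisfies*
$$\sum_{|y|=k}w(o,y)^2\le\tfrac12\qquad\text{and}\qquad\beta^{k'}\sum_{|y|=k'}|w(o,y)|\le\tfrac12;$$

*(b) for every member, (4.1) has only the zero solution;*

*(c) some member satisfies $\sup gK<1$.*

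*Then, for every member $g$ and every $\delta>0$, there are local weights such that, with high probability, $A-\theta J\preceq\Lambda$ and $\operatorname{Tr}\Lambda\le(\operatorname{cost}(g)+\delta)n$.*

The conditioning in the proof comes from Bordenave and Caputo [BCa]. Passing from a non-backtracking operator to a symmetric one is a standard device; see [BCo, FM].

*Proof.* Orient the edges at random. Add to each color the orientation and, in the block model, the two labels. Condition on the labels, on the hidden vertices and their edges, and on the randomly ordered list of colors at every other vertex.

Any color-respecting matching which yields a simple graph reproduces these data. Indeed, the degrees are unchanged, and induction on $j\le r$ shows that each half-edge keeps its value of $\tau_j$. All these graphs are equally likely. The conditional law is therefore that of Section 3, conditioned on simplicity.

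The frequencies of the vertex types converge to positive limits. Since degrees are bounded, simplicity has probability bounded away from zero [BCa, Section 4]. Moreover, $PW\Pi$ converges to the mean offspring matrix of the branching process, and the color sequence of any path occurs in $T$ with positive probability. By (a), all members of the family are contracting once $k$ is replaced by a large multiple. Thus Proposition 3.1 applies.

Suppose that $\mathcal H(g)f=0$ on the finite graph. Put $m=n^{-1}\sum_u\sqrt{g_u}f_u$ and $\xi=-\theta m\sqrt g$. By (2.2), $\varphi=wM(W\varphi+\xi)$. Since $\xi$ is a function of the color, this reads
$$\varphi=B_w\varphi+\bar\varphi,\qquad\bar\varphi:=wP(W\varphi+\xi).$$
As $\Pi B_w=0$, we have $\bar\varphi=\Pi\varphi$. Proposition 3.1 now gives
$$\bar\varphi=wP(W\bar\varphi+\xi)+o(\|\bar\varphi\|),\qquad m=\frac1n\sum_u\sqrt{g_u}\Big(\xi_u+\sum_v\bar\varphi_{uv}\Big).$$
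This finite-dimensional system converges, uniformly over the family, to (4.1) with the enlarged colors.

A solution of the enlarged system does not depend on the orientation or on $x_u$. It therefore has the form $\varphi'+x_v\varphi''$, where $\varphi'$ and $\varphi''$ depend only on $c(uv)$. The pair $(\varphi',m)$ solves (4.1), so it vanishes by (b). The remaining part satisfies
$$\varphi''_{uv}=\beta w_{uv}\,\mathbb E_{\rm e}\Big[\sum_{y\ne u}\varphi''_{vy}\,\Big|\,c(uv)\Big].$$
Iterating and using (a) gives $\varphi''=0$.

By compactness, the limiting systems have least singular value bounded below. Hence $\bar\varphi=0$ and $m=0$ for large $n$, and then $\varphi=0$ and $f=0$. So, with high probability, every $\mathcal H(g)$ in the family is invertible. Since $\mathcal H(g)\succeq I-gK$, one of them is positive definite by (c). By continuity, all of them are.

Consequently, $A-\theta J\preceq\Lambda(g)$ on $S=\{g>0\}$. The entries outside $S\times S$ are dominated by the diagonal matrix of their absolute row sums. For small $\delta'>0$, we may therefore take
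$$\Lambda_u=\Lambda(g)_u\mathbb 1_{u\in S}+K_u\mathbb 1_{u\notin S}+\sum_{v\notin S}|A_{uv}|+|\theta|\big(\mathbb P[o\notin S]+\delta'\big).$$
The average of these weights converges to $\operatorname{cost}(g)+|\theta|\delta'$. ∎

### 4.2. From measurable to simple weights

We need two lemmas to verify condition (b).

**Lemma 4.3.** *Suppose that a simple $g\ge0$ satisfies the first inequality in (a), and that $\mathcal H(g)$ is injective on $L^2$. Then (4.1) has only the zero solution.*

*Proof.* Given a solution $(\varphi,m)$, set $\varphi^0=\varphi$ and $\varphi^{j+1}_{uv}=w_{uv}(\xi_v+\sum_{y\ne u}\varphi^j_{vy})$. Then $\varphi^{j+1}-\varphi^j$ is a sum, over the edges of generation $j$, of a path weight times $\varphi^1-\varphi^0$.

Given the colors up to generation $j$, these last factors are bounded and independent. They are centered by (4.1). Hence $\|\varphi^{j+1}-\varphi^j\|_2^2\le C2^{-j/k}$.

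The martingale $\varphi^j$ thus converges to a solution $\varphi^\infty$ of the first equation in (2.2), with conditional mean $\varphi$. The function $f=\xi_o+\sum_v\varphi^\infty_{ov}$ satisfies $H(w)f=\xi$ and $\mathbb E[\sqrt gf]=m$. So $\mathcal H(g)f=0$, and $f=0$. It follows that $m=0$ and $\varphi^\infty=0$, whence $\varphi=0$. ∎

**Lemma 4.4.** *Given $\Delta$ and $k$, there are $c,\delta>0$ with the following property. Let $g\ge0$ be simple, supported on $\{D_o\le\Delta\}$, and satisfy the first inequality in (a). Then $\langle f,H(w)f\rangle\ge c\|f\|^2$ for all $f\in L^2$ with $\mathbb P[f\ne0]<\delta$.*

*Proof.* By approximation with local functions and by local convergence, it suffices to prove this on $G(n,d/n)$ for vectors supported on a set $S$ of at most $\delta n$ vertices. Write
$$\langle f,H(w)f\rangle=\|f\|^2+\sum_eQ_e,\qquad Q_{\{u,v\}}=\frac{(f_u-w_{uv}f_v)^2}{1-w_{uv}^2}-f_u^2.$$
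The last expression is symmetric in $u$ and $v$. It is non-negative unless both lie in $S$.

Let $\Phi$ be an oriented subgraph with out-degrees at most one. Put $(Vf)_u=w_{uv}f_v$ if $u\to v$ in $\Phi$, and $(Vf)_u=0$ if $u$ has no out-edge. Then $\|V\|^2\le\Delta$. Applying (a) in the universal cover gives $\|V^k\|^2\le1/2$. Hence, for some $c=c(\Delta,k)>0$,
$$\|f\|^2+\sum_{e\in\Phi}Q_e\ge\|(I-V)f\|^2\ge2c\|f\|^2.\tag{4.2}$$

For small $\delta$, a standard first moment bound shows that, with high probability, every set $S'$ of at most $\delta n$ vertices spans at most $(1+c)|S'|$ edges. By Hall's theorem, each edge inside $S$ can then distribute a mass $1/(1+c)$ between its endpoints so that no vertex receives more than $1$.

This fractional matching between edges and vertices is an average of integral matchings. So there is a random $\Phi$ inside $S$ which contains each edge there with probability $1/(1+c)$. Averaging (4.2) gives $\sum_{e\subseteq S}Q_e\ge(1+c)(2c-1)\|f\|^2\ge(c-1)\|f\|^2$, as required. ∎

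*Proof of Proposition 4.1.* Consider the functions $g_z$ of Lemma 2.2 for $z\in[\epsilon,Z]$, where $Z$ exceeds both $\epsilon$ and the maximum of $K$ on $\{D_o\le\Delta\}$. By Proposition 2.1(ii), $\mathcal H(g_z)\succeq c_1>0$ on $L^2$, uniformly in $z$.

Fix $k$ such that $\sum_{|y|=k}w_z(o,y)^2\le1/4$ for all $z$. Also, $\sup_z\beta^{k'}\sum_{|y|=k'}|w_z(o,y)|$ tends to $0$ in probability as $k'\to\infty$. This is trivial if $\beta=0$. Otherwise it follows from $w_z(o,y)\le CG_\epsilon(o,y)$ and $\chi_{\epsilon,\Delta}(\beta)<\infty$.

As $r=R\to\infty$, the simple functions $\mathbb E[g_z\mid\tau(o)]$ converge almost surely to $g_z$. The convergence is uniform in $z$, since the $g_z$ are uniformly Lipschitz in $z$.

Choose $k'$ large and then $r=R$ large. Set these functions to zero at every vertex where an inequality in (a) fails for some $z$. This happens with arbitrarily small probability. The resulting functions are still simple, and they satisfy (a), because the edge weights between the surviving vertices are unchanged.

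In this way we obtain continuous families $(g_z^j)$ satisfying (a) with the same $k$, and also (c), such that $\sup_z|g^j_z-g_z|\to0$ in probability. Their non-zero values stay in a compact subset of $(0,\infty)$. Hence
$$\operatorname{cost}(g^j_\epsilon)\to\operatorname{cost}(g_\epsilon)\le s+\epsilon+2\mathbb E[K\mathbb 1_{D_o>\Delta}].$$
By Lemmas 4.2 and 4.3, it remains to show that, for large $j$, every $\mathcal H(g^j_z)$ is injective on $L^2$.

Suppose instead that $\mathcal H_j=\mathcal H(g^j_{z_j})$ annihilates a unit vector $f_j$ for infinitely many $j$. Apply the subsequence splitting lemma [KP] to $f_j^2$. Along a subsequence, $f_j=f_j'+f_j''$ with disjoint supports, where $(f_j')^2$ is uniformly integrable and $\mathbb P[f_j''\ne0]\to0$.

The coefficients of $\mathcal H_j-\mathcal H(g_{z_j})$ are bounded and tend to zero in probability. Therefore
$$\langle f'_j,\mathcal H_jf_j'\rangle\ge c_1\|f_j'\|^2-o(1).$$
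The rank-one part of $\mathcal H_j$ sends $f''_j$ to a vector of norm $o(1)$. The remaining part sends it to a vector of bounded norm, supported on an event of probability $o(1)$. Thus $\langle f_j',\mathcal H_jf_j''\rangle\to0$. By Lemma 4.4, $\langle f''_j,\mathcal H_jf''_j\rangle\ge c\|f''_j\|^2-o(1)$.

Adding these estimates gives $0\ge\min(c,c_1)-o(1)$, a contradiction. ∎

## 5. Large degrees

In this section, $\mu=\delta_1$, $\theta=d$, and $d$ is large. We write $N$ for a Poisson$(d)$ variable, and $\tilde O$ hides powers of $\log d$.

**Proposition 5.1.** *We have $s=2\sqrt d(1-\frac5{8d}+O(d^{-2}))$. Moreover, uniformly in $0<z\le d^{-3}$ and $\Delta\ge2d$,*
$$\limsup_{k\to\infty}\Big(\mathbb E\sum_{|y|=k}w_z(o,y)\Big)^{1/k}=\sqrt d\Big(1-\frac{1+o(1)}{8d}\Big).\tag{5.1}$$

We have no formula for $\Lambda^*$. Instead, we construct nearly optimal weights, and show that near-optimality determines $w_z$ on most edges.

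### 5.1. Stability of the optimum

Let $\mathcal D=\{k\in\mathbb N:|k-d|\le\sqrt d\log d\}$. A vertex is *typical* if its degree lies in $\mathcal D$, and an edge is typical if both of its ends are. The probability of being atypical decays faster than any power of $d$.

For an edge with $g_u,g_v>0$, put
$$\zeta_{uv}=w_{uv}\sqrt{g_v/g_u}=g_v(1-w_{uv}^2),\qquad t_{uv}=\zeta_{uv}\sqrt{D_v(1-1/D_u)},\qquad\pi_{uv}=\sqrt{\frac{1-1/D_u}{D_v}}.$$
Suppose that $g>0$ at typical vertices. On typical edges,
$$w_{uv}^2=\frac{t_{uv}t_{vu}}{\sqrt{(D_u-1)(D_v-1)}}.\tag{5.2}$$
The definitions give $\Lambda(g)_u=g_u^{-1}+\sum_{v\sim u:\,g_v>0}\zeta_{uv}$ and $g_u^{-1}=\zeta_{vu}^{-1}-\zeta_{uv}$. So, for typical $u$,
$$\Lambda(g)_u\ge\sum_{v\sim u\text{ typical}}\Big(\frac1{D_u\zeta_{vu}}+\Big(1-\frac1{D_u}\Big)\zeta_{uv}\Big),$$
with equality if all neighbors of $u$ are typical. Applying mass transport to the first term yields
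$$\mathbb E[\Lambda(g)\mathbb 1_{\rm typ}]\ge\hat s+d\,\mathbb E_{\rm e}\Big[\mathbb 1_{\rm typ}\,\pi\,\frac{(t-1)^2}{t}\Big],\qquad\hat s:=2d\,\mathbb E_{\rm e}[\mathbb 1_{\rm typ}\,\pi].\tag{5.3}$$
Under $\mathbb E_{\rm e}$, the two degrees are independent copies of $N+1$. We have $\mathbb E\sqrt{N/(N+1)}=1-\frac1{2d}+O(d^{-2})$ and
$$d\,\mathbb E(N+1)^{-1/2}=\mathbb E\sqrt N=\sqrt d\Big(1-\frac1{8d}+O(d^{-2})\Big).\tag{5.4}$$
Hence $\hat s=2\sqrt d(1-\frac5{8d}+O(d^{-2}))$.

**Lemma 5.2.** *We have $s\le\hat s+O(d^{-23/10})$.*

*Proof.* We apply Lemma 4.2 with $\beta=0$, $r=1$, and $R=\max\mathcal D$ to the family
$$g_u=g(D_u),\qquad g(k)=\eta\,\frac{\sqrt{k-1}}{k-2}\,\mathbb 1_{k\in\mathcal D},\qquad0\le\eta\le\eta_1:=1-d^{-7/5}.$$
Condition (c) holds at $\eta=0$.

At $\eta=\eta_1$, a typical edge has $w^2=1/d+\tilde O(d^{-3/2})$. Therefore
$$t_{uv}=\eta_1\Big(1+\frac3{2d}\Big)\Big(1-\frac1d\Big)\Big(1-\frac1{2d}\Big)+\tilde O(d^{-3/2})=1-(1+o(1))d^{-7/5}.$$
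By (5.2), a typical path $u_0,\dots,u_k$ has squared weight at most $2(\max t)^{2k}\prod_{i<k}(D_{u_i}-1)^{-1}$. These bounds sum to at most $4(\max t)^{2k}$. Since $w$ increases with $\eta$, condition (a) holds for the whole family.

At $\eta=\eta_1$, inequality (5.3) is an equality up to $O(d^{-10})$. Thus $\operatorname{cost}(g)=\hat s+O(\sqrt d\cdot d^{-14/5})$. In view of (2.1), it only remains to check (b), and we may assume that $\eta>0$.

Consider a solution of (4.1). Since $r=1$, on typical edges it has the form $\varphi_{uv}=\sqrt{g_u}\,\zeta_{uv}\tilde F$, where $\tilde F$ depends only on $\tau_1(uv)$. Let $F(k)$ be the mean of $\tilde F$ given $D_v=k$, with $F=0$ off $\mathcal D$. Write $\zeta(k,l)$ for $\zeta_{uv}$ when $D_u=k$ and $D_v=l$. For $k\in\mathcal D$, the mean equations give
$$X(k):=\mathbb E[\zeta(k,N+1)F(N+1)],\qquad F(k)=-dm+(k-1)X(k),$$
$$m=\mathbb E\big[g(N)(F(N)+X(N))\big].$$
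If $F=0$, then $X=0$ and $m=0$, and (4.1) gives $\tilde F=0$. Otherwise, normalize so that $\max|F|=1$.

Put $\bar k=(k-d)/\sqrt d$, $a=\mathbb E[\bar NF(N)]$, and $b=\mathbb EF(N)$. Let $\approx$ denote equality up to $\tilde O(d^{-1/2})$. On $\mathcal D$, we have $\sqrt d\,g\approx\eta$ and
$$X(k)=\mathbb E[(N/d)g(N)F(N)]+O(d^{-3/2}).$$
Hence $\sqrt dX(k)\approx\eta b$ and $d(X(k)-m)\approx\eta a-\eta^2b$. It follows that
$$F(k)=(k-1-d)X(k)+d(X(k)-m)\approx\eta b\bar k+\eta(a-\eta b).$$
Multiplying by $\bar k$ and averaging gives $a\approx\eta b$. Averaging directly then gives $b\approx0$. So $F\approx0$, which contradicts the normalization. ∎

From now on, let $g=g_z$ and $w=w_z$, with $z\le d^{-3}$ and $\Delta\ge2d$. The left side of (5.3) is at most $s+z$. Letting $z\to0$ shows that $s\ge\hat s$, which proves the first assertion of Proposition 5.1. Combining (5.3) with Lemma 5.2 also gives
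$$\mathbb E_{\rm e}\big[\mathbb 1_{\rm typ}(t-1)^2/t\big]=O(d^{-14/5}).\tag{5.5}$$

### 5.2. The growth rate

*Proof of the lower bound in (5.1).* Give each path $o=u_0,\dots,u_k$ of typical vertices the weight $\prod_{i\le k}(D_{u_i}-1)^{-1/2}$. Let $\mathbb Q$ be the resulting normalized measure on pairs consisting of a tree and a path.

In a copy of $T$ in which $v$ has $N_v$ children, put
$$Z_j=\sum_{|y|=j}\ \prod_{v\in[o,y]}\mathbb 1_{N_v+1\in\mathcal D}\,N_v^{-1/2},\qquad\kappa=\mathbb E\big[\sqrt N\,\mathbb 1_{N+1\in\mathcal D}\big].$$
Then $\mathbb EZ_{j+1}=\kappa\,\mathbb EZ_j$ and $\mathbb EZ_{j+1}^2\le\mathbb EZ_j^2+d(\mathbb EZ_j)^2$. Since $\kappa^2\ge d-1$, induction gives $\mathbb EZ_j^2\le2(\mathbb EZ_j)^2$.

By mass transport, the normalizing constant of $\mathbb Q$ is $d\,\mathbb EZ_0\,\mathbb EZ_{k-1}$. Likewise, under $\mathbb Q$, the tree seen from the edge $u_iu_{i+1}$ has density proportional to $Z_iZ'_{k-1-i}$ with respect to $\mathbb E_{\rm e}$. Here $Z$ and $Z'$ are computed in the two independent branches. This density has $L^2$ norm at most $2$.

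As $\log^2t\le(t-1)^2/t$, (5.5) gives $|\mathbb E_{\mathbb Q}\log t|=O(d^{-7/5})$ for each edge of the path, in either direction. By (5.2) and Jensen's inequality,
$$\mathbb E\sum_{|y|=k}w(o,y)\ge c(d)\,\kappa^k\exp(-Ckd^{-7/5}).$$
The lower bound now follows from (5.4). ∎

For the upper bound, paths might concentrate on the rare edges where (5.5) says little. We control these edges by first lowering the power of $w$ slightly, and then using norm regularization.

*Proof of the upper bound in (5.1).* Fix $\gamma\in(0,1/10)$. Below, $o(1)$ refers to $d\to\infty$ with $\gamma$ fixed. Put
$$\alpha=\frac{1-4\gamma}{4(1-3\gamma)}<\frac14,\qquad\omega=1+\frac{\alpha-2\alpha^2-\gamma}d,\qquad\psi_u=\min\Big(1,\frac{2d}{D_u}\Big),$$
and define
$$\tilde w_{uv}=\omega\,d^{2\alpha-1}w_{uv}^{4\alpha}\,\psi_u\psi_v.$$
Since $w\le1$, we have $\tilde w_{uv}\le o(d^{-1/2})\psi_u\psi_v$ on every edge. We claim that $H=H(\tilde w)$ is bounded below by a positive constant on $L^2$.

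On typical edges, (5.2) gives
$$\tilde w_{uv}=\frac\omega d\,q_uq_v\,\Theta_{uv},\qquad q_u=\Big(\frac{D_u-1}d\Big)^{-\alpha},\qquad\Theta_{uv}=(t_{uv}t_{vu})^{2\alpha}.$$
We have $\Theta_{uv}\le2\sqrt d$ and $\Theta_{uv}\le\max(1,t_{uv},t_{vu})$. Considering separately whether or not both $t_{uv}$ and $t_{vu}$ lie in $[1/2,2]$, we find that $(\Theta_{uv}-1)^2$ is at most $C\sqrt d$ times the sum of $(t-1)^2/t$ over the two directions. So, by (5.5),
$$\mathbb E_{\rm e}[\mathbb 1_{\rm typ}(\Theta-1)^2]=O(d^{-23/10}).\tag{5.6}$$

*The constant function.* We have $H\mathbf 1=1-\sum_v\tilde w_{ov}/(1+\tilde w_{ov})$. By (5.6) and Cauchy–Schwarz, up to an error of $L^2$ norm $o(1/d)$,
$$H\mathbf 1=1+\frac1d-Y,\qquad Y=\frac\omega d\sum_{v\sim o}\mathbb 1_{\rm typ}\,q_oq_v.$$
Taylor expansion gives $\mathbb EY=\omega(1+\alpha(\alpha+1)/d+O(d^{-2}))$. It also gives $Y=1+(1-\alpha)(D_o-d)/d$ up to an error of $L^2$ norm $O(1/d)$. Therefore
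$$\langle\mathbf 1,H\mathbf 1\rangle=\frac{(1-\alpha)^2+\gamma+o(1)}d,\qquad\operatorname{Var}(H\mathbf 1)=\frac{(1-\alpha)^2+o(1)}d.\tag{5.7}$$

*The orthogonal complement.* We use the regularization theorem of [LLV], which extends [FO]. With high probability, any reduction of the edge weights of $G(n,d/n)$ at $10n/d$ or fewer vertices which leaves row sums at most $2d$ yields a matrix within $O(\sqrt d)$ of $dJ$ in norm. Apply this to $A'_{uv}=\psi_u\psi_vA_{uv}$ and pass to the local limit. We get $\|A'-dJ\|=O(\sqrt d)$ on $L^2$.

Call an edge *bad* if it is atypical or if $|\Theta-1|>d^{-1/10}$. Let $S$ be the event that $o$ meets a bad edge. By (5.6), $\mathbb P[S]=O(1/d)$, so $\|\mathbb 1_SA'\mathbb 1_S\|=O(\sqrt d)$.

On the other edges, $\tilde w=(1+o(1))/d$. Hence the off-diagonal part of $H$ differs entrywise from $-A'/d$ by at most
$$o(1/d)\,A'+o(d^{-1/2})\,\mathbb 1_SA'\mathbb 1_S,$$
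which has norm $o(1)$. The diagonal of $H$ is at least $1$, so the compression of $H$ to $\mathbf 1^\perp$ is at least $1-o(1)$. By (5.7), the Schur complement on the constants is positive. This proves the claim.

*Summing over paths.* Write $H=L(I-V)$ with $L$ large. Then $V$ has non-negative entries and $\|V\|_{L^2\to L^2}<1$. By (2.3),
$$\tilde w(\cdot,o)=L^{-1}\sum_{i<j}V^i\delta_o+V^j\tilde w(\cdot,o).$$
The last term is at most $V^j\mathbf 1$, which almost surely tends to zero at every vertex. Thus
$$\mathbb E\sum_y\tilde w(o,y)=L^{-1}\sum_i\langle\mathbf 1,V^i\mathbf 1\rangle<\infty.\tag{5.8}$$

Finally, factor each edge weight as
$$w=(w^2)^{2\gamma}\,\big(w^{4\alpha}\psi_u\psi_v\big)^{1-3\gamma}\,\big((\psi_u\psi_v)^{-(1-3\gamma)/\gamma}\big)^{\gamma},$$
and apply Hölder's inequality to $\mathbb E\sum_{|y|=k}$. The path sums of $w^2$ have growth rate at most $1$, by Lemma 2.2. Those of $w^{4\alpha}\psi_u\psi_v$ have growth rate at most $d^{1-2\alpha}/\omega$, by (5.8).

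For the third factor, note that under $d^{-k}\mathbb E\sum_{|y|=k}$ the interior degrees of the path are independent copies of $N+2$. Its growth rate is therefore $d(1+O(d^{-2}))$.

Since $(1-2\alpha)(1-3\gamma)+\gamma=1/2$, the left side of (5.1) is at most
$$\sqrt d\,\Big(1-\frac{(1-3\gamma)(\alpha-2\alpha^2-\gamma)}{d}+O(d^{-2})\Big).$$
The numerator tends to $1/8$ as $\gamma\to0$. ∎

## 6. Proof of Theorems 1.2 to 1.4

*Proof of Theorem 1.2.* If $\mu$ has finite support, the definition of $s$ supplies the local solution. Proposition 4.1, with $\beta=0$ and $\Delta$ large, supplies the local weights.

For general $\mu$, round the non-zero entries to finitely many non-zero values, with mean error at most $\delta$. Call the resulting matrix $A^\delta$. With high probability, $\sum_{u,v}|A_{uv}-A^\delta_{uv}|\le2d\delta n$. This bounds the change in the value of every solution. Adding $\sum_v|A_{uv}-A_{uv}^\delta|$ to $\Lambda_u$ turns local weights for $A^\delta$ into local weights for $A$. The constants $s$ of the rounded models are Cauchy as $\delta\to0$, and their limit has the required properties. ∎

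*Proof of Theorem 1.3.* Let $I$ be the set of $\beta\in[0,1]$ such that $\chi_{z,\Delta}(\beta)\le1/z$ for all $z$ and $\Delta$. By monotone convergence, $I$ is a closed interval $[0,\beta_c]$. Set $\lambda_{\rm SDP}(d)=\beta_c\sqrt d$.

If $\beta\le\beta_c$, then Proposition 4.1 and (2.1) give $\operatorname{SDP}(A-dJ)/n\to s$. If $\beta>\beta_c$, then $s_\beta>s$ by Lemma 2.3, and the labelled version of (2.1) gives the second assertion.

Suppose now only that $\chi_{z,\Delta}(\beta)$ is finite for all small $z$ and all large $\Delta$. Then Proposition 4.1 and the labelled version of (2.1) force $s_\beta=s$, so $\beta\le\beta_c$ by Lemma 2.3. By Cauchy–Schwarz and Lemma 2.2, this finiteness holds at $\beta=d^{-1/2}$. Hence $\lambda_{\rm SDP}(d)\ge1$. ∎

*Proof of Theorem 1.4.* The expansion of $s(d)$ is part of Proposition 5.1. By the preceding proof, $\beta\le\beta_c$ if and only if $\chi_{z,\Delta}(\beta)<\infty$ for all $z\le d^{-3}$ and $\Delta\ge2d$. By Lemma 2.2 and (5.1), each of these power series in $\beta$ has radius of convergence
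$$\frac1{\sqrt d}\Big(1+\frac{1+o(1)}{8d}\Big),$$
uniformly in $z$ and $\Delta$. Multiplying by $\sqrt d$ gives the result. ∎
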